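\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tam}{tam}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
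\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\mr}{\mathrm}
\newcommand{\mb}{\mathbf}
\newcommand{\br}{\bar{\rho}}
\newcommand{\vpi}{\varpi}
\newcommand{\gal}[1]{\Gamma_{#1}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}

\title[The adjoint Bloch--Kato formula]{The Adjoint Bloch--Kato Formula for
Hilbert Modular Forms beyond the Fontaine--Laffaille Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Pi$ be a Hilbert modular newform of regular weight over a totally real
field in which $p$ is unramified. Under hypotheses on the residual
representation alone, we prove one divisibility in the $p$-part of the
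Bloch--Kato formula for $L(\ad^0\Pi,1)$, and we show that the truth of the full
formula depends only on the residual representation. We deduce the formula for
every such $\Pi$ that is congruent to a form of small weight and level prime to
$p$. The weight and level of $\Pi$ itself are arbitrary. The proof pairs two
Fourier coefficient functionals on completed cohomology by Poincar\'e duality,
and evaluates the result at classical points by an explicit reciprocity law.
\end{abstract}

\maketitle

\section{Introduction}

Fix a totally real field $F$ of degree $d$, a prime $p$, and an isomorphism
$\iota\colon\Qpb\to\C$. Consider a regular C-algebraic cuspidal representation
$\Pi$ of $\mr{GL}_2(\A_F)$, of weights $k_\tau\geq2$. Its Galois representation
can be written $\rho\colon\gal F\to\mr{GL}_2(\OO)$, where $\OO$ is the ring of
integers of a large enough finite extension $E/\Q_p$. Put $W=\ad^0(\rho)$,
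$W_E=W\otimes E$ and $W_{E/\OO}=W\otimes E/\OO$. Write $\lg$ for length over
$\OO$, and $\ord$ for the valuation giving a uniformizer $\vpi$ the value $1$.
The conjecture of Bloch and Kato \cite{bk} predicts that $H^1_f(F,W_E)=0$ and that
\begin{equation}\label{BK}
\lg H^1_f(F,W_{E/\OO})+\sum_{v\nmid\infty}\tam_v
=\ord\frac{L(\ad^0\Pi,1)}{\Omega}.
\end{equation}
Here $\tam_v$ is the valuation of the local Tamagawa number of $W(1)$, and
$\Omega$ is Deligne's period, computed in the cohomology of the Hilbert modular
variety. Both are defined in \S\ref{setup}. We write $\delta(\Pi)$ for the left
side of \eqref{BK} minus the right side.

Khare and Patrikis \cite{kp} divide the problem into three stages:
\begin{enumerate}
\item the vanishing of the rational Selmer group;
\item an explicit bound for the Selmer group with divisible coefficients;
\item the formula \eqref{BK}.
\end{enumerate}
After Wiles \cite{wiles} and Kisin \cite{kisin}, the first stage was settled in
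great generality by Allen \cite{allen} and Newton--Thorne \cite{nt}. The second
is the subject of \cite{kp}, whose bound holds for all weights and levels but
is not sharp. The third was reached by Diamond--Flach--Guo \cite{dfg} over $\Q$
and by Dimitrov \cite{dim09} over totally real fields, in both cases for $\Pi$
unramified at $p$ and of weight small compared with $p$. Hida theory gives
related formulas for ordinary forms, and \cite{ikm} relates congruence ideals
to Tamagawa numbers away from $p$. Two further projects are announced in
\cite{kp}: sharp bounds in parallel weight two, by Skinner--Sweeting, and exact
formulas over $\Q$ through the $p$-adic Langlands correspondence for
$\mr{GL}_2(\Q_p)$, by Diamond--Iyengar--Khare--Manning.

Outside the Fontaine--Laffaille and ordinary ranges there is no usable
description of the potentially semistable deformation rings, nor of the
integral $p$-adic Hodge theory behind $\tam_v$. When $F_v\neq\Q_p$ there is also
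no $p$-adic Langlands correspondence to replace them. We give an approach to
(3) that needs none of these. Its hypotheses concern only the reduction $\br$.

\begin{assumption}\label{ass}
\leavevmode
\begin{enumerate}
\item $p\geq7$ is unramified in $F$, and the image of $\br$ contains a
conjugate of $\mr{SL}_2(\F_p)$.
\item The tensor induction $\As(\br)$ of $\br$ to $\gal\Q$ is absolutely irreducible.
\item $H^0(F_v,\ad^0(\br)(1))=0$ for every $v\mid p$.
\end{enumerate}
\end{assumption}

Call a second regular C-algebraic cuspidal representation $\Pi_1$
\emph{congruent} to $\Pi$ if its residual representation is a twist of $\br$.

\begin{thm}\label{main}
Let $\Pi$ have any weight and any level, and suppose that Assumption \ref{ass} holds.
\begin{enumerate}
\item We have $\delta(\Pi)\geq0$.
\item If $\Pi_1$ is congruent to $\Pi$, then \eqref{BK} holds for $\Pi$ if and
only if it holds for $\Pi_1$.
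\item Suppose that $\Pi$ is congruent to some $\Pi_1$ which is unramified above
$p$ and whose weights satisfy $\sum_\tau(k_{1,\tau}-1)<p-1$ and
$2k_{1,\tau}<p$. Then \eqref{BK} holds for $\Pi$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
Let $\Pi_1$ have all weights at least $3$, and suppose that it is neither CM
nor a twist of one of its nontrivial internal conjugates in the sense of
\cite{dim05}. For all but finitely many $p$, the formula \eqref{BK} holds for
every $\Pi$ congruent to $\Pi_1$.
\end{cor}

\begin{rmk}
In part (3), $\Pi$ may be supercuspidal above $p$ with arbitrarily large
conductor, or have weight and slope much larger than $p$, and $p$ may be inert
in $F$. The small weight condition is a real restriction on $\br$, however.
Without it we prove only parts (1) and (2).
\end{rmk}

The proof takes place over the deformation ring $R$ of $\br$ with no condition
at $p$, a complete intersection of relative dimension $2d$. We localize the
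completed cohomology of the Hilbert modular variety at a character of large
order $p^{m-1}$ of the upper unipotent subgroup. This gives a finite
``Whittaker space''. The key point (Proposition \ref{pairing}) is that
Poincar\'e duality induces a pairing on it whose denominators disappear as
$m\to\infty$. Fourier coefficients at two cusps define vectors $P$ and $P'$, and
$\langle P',P\rangle$ is then a nearly integral section of the dualizing module
of a finite quotient of $R$. The reciprocity law (Theorem \ref{recip}) shows
that its valuation at a classical point $\Pi$ is exactly $\delta(\Pi)$. Parts
(1) and (2) follow at once.

Several ideas are borrowed. Restriction of completed cohomology to a cusp is
due to Colmez--Wang \cite{cw} for modular curves. The Lie algebra module in
\S\ref{reciprocity} is a several-variable form of Colmez's Kirillov model
\cite{colmez}, with the action found by Dospinescu \cite{dos}. Its relation to
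Fontaine's operator parallels work of Pan \cite{pan} and Jiang \cite{jiang}.
Proposition \ref{support} uses Sorgdrager's method of Casimir symbols
\cite{sor}; for generic $\br$, dimension bounds of this kind go back to
\cite{bhhms}. Duality was used to produce adjoint zeta elements in Hida
families in \cite{ikmu}, and transporting a formula along congruences is
familiar from \cite{epw}. The new ingredients are the integrality of the
pairing and its evaluation.

We write $\kappa$ for the cyclotomic character, of Hodge--Tate weight $1$, and
$\F$ for the residue field of $\OO$. Let $C$ be the completion of $\Qpb$. We
suppress $\iota$, and write $a\sim b$ if $a/b$ is a unit in $\OO_C$. The letter
$\tau$ runs over the embeddings $F\to E$. Finally, $n_\tau=k_\tau-2$,
$|k|=\sum k_\tau$ and $\Gamma(k)=\prod(k_\tau-1)!$.

\section{Setup and preliminary reductions}\label{setup}

Assumption \ref{ass} is in force from now on. Let $l$ be an integer prime to
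$p$, divisible by $2$, by the discriminant of $F$, and by all primes other than
$p$ at which the representations under discussion ramify. Let $S$ be the set
of places dividing $pl\infty$. For a set of places $S'$, let $L^{S'}$ be
$L(\ad^0\Pi,1)$ without its Euler factors $L_v$ at $v\in S'$.

\subsection*{The period and the Tamagawa numbers}
Let $\sigma=\bigotimes\Sym^{n_\tau}$, twisted by the powers of the determinant
that make it the coefficient system for $\Pi$. Let $H(\Pi)$ be the multiplicity
space of $\Pi^\infty$ in the degree $d$ cohomology of the Hilbert modular
tower. It has Betti, de Rham and \'etale realizations of dimension $2^d$. By
\cite{bl} and Assumption \ref{ass}(2), the last is a twist of $\As(\rho)$. The de
Rham comparison theorem, which respects Poincar\'e duality \cite{dllz,llz},
therefore gives a canonical isomorphism
\[
\End H(\Pi)_{\dR}=\textstyle\bigotimes_\tau\End(D_\tau),
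\]
where $D_\tau$ is the $\tau$-component of $D_{\dR}(\rho)$. Choose a generator
$N_\tau$ of $\Fil^{k_\tau-1}\ad^0D_\tau$ and an element
$T_\tau\in\Fil^0\ad^0D_\tau$ with eigenvalues $\pm1$. Together these form a
basis of $\Fil^0=\bigoplus_\tau\Fil^0\ad^0D_\tau$. With $F_\infty$ the linear
involution of Betti cohomology induced by complex conjugation, put
\[
\Omega=(2\pi i)^{2d}\tr\bigl(F_\infty\circ\textstyle\bigotimes_\tau N_\tau\mid H(\Pi)\bigr).
\]

\begin{rmk}
Suppose that $H(\Pi)$ is, up to twist, the tensor induction of a rank two motive
attached to $\Pi$. This holds for $F=\Q$ and is expected in general. Deligne's
period of $\ad^0(1)$ is the determinant of the trace pairing between $\Fil^0$
and $2\pi i$ times the $(-1)$-eigenspace of $F_\infty$. In an eigenbasis for
$F_\infty$, that eigenspace is spanned by the off-diagonal matrix units. The
factor at $\tau$ is thus
$\pm\frac12(2\pi i)^2\tr(F_\infty[T_\tau,N_\tau])=\pm(2\pi i)^2\tr(F_\infty N_\tau)$,
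and the product is $\pm\Omega$. Our definition does not require this motive to exist.
\end{rmk}

Since $\Pi_v$ is generic, $H^1_f(F_v,W(1))$ is finite for $v\nmid p$; let $m_v$ be
its length. For $v\mid p$, the Bloch--Kato exponential identifies
$H^1_f(F_v,W_E(1))$ with the dual of the $v$-part of $\Fil^0$. Let $m_v$ be the
length of the torsion of $H^1_f(F_v,W(1))$ plus the relative length of its free
quotient over the lattice dual to $(T_\tau,N_\tau)$. In both cases set
$\tam_v=m_v+\ord L_v$. This vanishes for $v\notin S$, and $\delta(\Pi)$ is
independent of the chosen basis.

\begin{lemma}\label{pt}
The map $\exp^*\colon H^1(\gal{F,S},W_E)\to\Fil^0$ is an isomorphism, and
$H^2(\gal{F,S},W)$ is finite. If $\det(\exp^*)$ is computed using $(T_\tau,N_\tau)$
and an $\OO$-basis of $H^1(\gal{F,S},W)$, then
\[
\delta(\Pi)=\lg H^2(\gal{F,S},W)+\ord\det(\exp^*)-\ord(L^S/\Omega).
\]
\end{lemma}
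\begin{proof}
The kernel of $\exp^*$ is $H^1_g(\gal{F,S},W_E)$, which is zero by
\cite[Theorem 1.1]{kp}. The Euler characteristic formula gives $h^1-h^2=2d$, and
the first assertions follow. Put $\mc Q=\bigoplus_{v\mid p}H^1(F_v,W)/H^1_f(F_v,W)$.
Poitou--Tate duality gives an exact sequence
\[
0\to H^1(\gal{F,S},W)\to\mc Q\to H^1_f(F,W_{E/\OO}(1))^\vee
\to H^2(\gal{F,S},W)\to\bigoplus_{v\in S}H^2(F_v,W)\to0.
\]
The middle term has the same length as $H^1_f(F,W_{E/\OO})$ by \cite{flach}. By
local duality, $\sum_{v\in S}m_v$ is the length of the last term plus
$\ord\det(\exp^*|_{\mc Q})$. Now add up lengths.
\end{proof}

\subsection*{The deformation ring}
Let $R$ be the universal deformation ring of $\br|_{\gal{F,S}}$ with determinant
$\det\rho$. Under Assumption \ref{ass}, it is an $\OO$-flat complete intersection
of relative dimension $2d$ \cite[\S6]{allen19}. Let $x\colon R\to\OO$ be the
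point given by $\rho$. If $\Pi_1$ is congruent to $\Pi$, then because $p$ is
odd, a twist of its Galois representation gives a second point $x_1$.

\begin{lemma}\label{ci}
There are $y_1,\dots,y_{2d}\in R$ such that $R_0=R/(y)$ is finite flat over
$\OO$, and $x$ and $x_1$ are \'etale points of $R_0[1/p]$. For any such choice,
$\Hom_\OO(R_0,\OO)$ is free over $R_0$ on a functional $\res$. If
$\mb1_x\in R_0[1/p]$ is the idempotent at $x$ and $J_x=\res(\mb1_x)^{-1}$, then
$J_x\mb1_x\in R_0$ and
\[
\ord J_x=\lg H^2(\gal{F,S},W)+\ord\det\bigl(dy\colon H^1(\gal{F,S},W)\to\OO^{2d}\bigr).
\]
\end{lemma}
\begin{proof}
By Lemma \ref{pt}, $R[1/p]$ is smooth at both points. Choose the $y_i$ in
$\mf a=\ker x\cap\ker x_1$ to be local coordinates at both. By prime avoidance,
we may change them by elements of $\mf a^2$ so that $(\vpi,y)$ is a system of
parameters. Then $R_0$ is a finite flat complete intersection. By Tate's theorem
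\cite[Appendix]{mr}, its dual is free of rank one, and $J_x$ generates both the
congruence ideal at $x$ and the Fitting ideal of $\mf p/(\mf p^2,y)$, where
$\mf p=\ker x$. The free quotient of $\mf p/\mf p^2$ is dual to $H^1(\gal{F,S},W)$,
and its torsion is dual to $H^2(\gal{F,S},W)$.
\end{proof}

Fix such elements and put $B=\OO[[y_1,\dots,y_{2d}]]$, so that $R$ is finite over $B$.

\subsection*{Completed cohomology}
Let $K_j\subset\mr{SL}_2(\OO_{F,p})$ be the principal congruence subgroup of
level $p^j$. Put $K=K_1$ and $\Lambda=\OO[[K]]$. Let $K^+\subset K$ be the
subgroup of upper unipotent matrices $n(b)$, $b\in p\OO_{F,p}$. The Lie algebra
$\mf g=\bigoplus_\tau\mf{sl}_2$ has standard generators $e_\tau,h_\tau,f_\tau$,
upper triangular subalgebras $\mf n\subset\mf b$, and Casimir elements
\[
\Delta_\tau=(h_\tau-1)^2+4e_\tau f_\tau.
\]

Let $\chi=\kappa\det\rho$ be the $p$-adic avatar of the central character. The
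tame level $U^p$ consists of the integral matrices with diagonal entries
$\equiv1\pmod l$ and lower left entry $\equiv0\pmod{l'}$, where $l'$ is a power
of $l$. We take $l$ so divisible that $U^p$ has neat image in $\mr{PGL}_2$ and
all Hecke characters in use have tame conductor dividing $l$. We then take $l'$
so large that, for $v\mid l$, the characteristic functions of the cosets of
$1+l\OO_{F_v}$ in $\OO_{F_v}^\times$ are $U_v$-fixed in the Kirillov models of the
finitely many representations in use.

Let $Y_j$ be the quotient of the Hilbert modular tower by $U^pK_j$ and the centre
of $\mr{GL}_2(\A_F^\infty)$. A representation of $K_j$ gives a local system on
$Y_j$ once we prescribe the central character $\chi$. With $\mf m$ the maximal
ideal attached to $\br$, put
\[
\mb H=\varprojlim_jH^d(Y_{j,\overline\Q},\OO)_{\mf m},
\]
the limit being taken along traces. Define $\mb H'$ in the same way from
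$\Pi^\vee$ and $\chi^{-1}$. Primes will always denote this dual construction.
Let $\V$ be the tensor induction of the universal deformation, twisted so that
$\V_x=H(\Pi)_{\text{\'et}}$; the twist depends only on $\chi$. Let $\gamma_\tau$
be the square of the difference of the two $\tau$-Sen weights. It is an analytic
function on the rigid generic fibre $\mf X$ of $R$.

\begin{prop}\label{completed}
\leavevmode
\begin{enumerate}
\item $\mb H$ and $\mb H'$ are finite free $\Lambda$-modules, dual to each other
up to a Tate twist. For a representation $V$ of $K_j$ that is finitely generated
over $\OO$, we have
$H^d(Y_j,V)_{\mf m}=(V\otimes\mb H)_{K_j}=\Hom_{K_j}(\mb H',V)(-d)$.
\item $\mb H=\V\otimes_RM$ and $\mb H'=\V^\vee(-d)\otimes_RM'$, where $M$ is an
$R[[K]]$-module that is finite free over $\Lambda$, and $M'=\Hom_\Lambda(M,\Lambda)$.
\item Let $D(K)$ be the algebra of locally analytic distributions. Then
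$\Delta_\tau$ acts as $\gamma_\tau$ on $D(K)\otimes_\Lambda M$ and on
$D(K)\otimes_\Lambda M'$.
\end{enumerate}
\end{prop}
\begin{proof}
Caraiani and Tamiozzo \cite{ct} show that, when $\br$ has non-solvable image,
the mod $p$ cohomology of a Hilbert modular variety localized at $\mf m$ lies in
degree $d$ and agrees with its compactly supported version. This passes to the
\'etale quotients $Y_j$, by Hochschild--Serre below degree $d$ and by duality
above it. Part (1) follows.

Let $\sigma_1$ run over the algebraic representations with weights of the same
parity as $\sigma$. Their matrix coefficients span a dense subspace of the
continuous functions on $K$, and also of the locally analytic ones. So an
endomorphism of the free module $\mb H$, or of $D(K)\otimes\mb H$, vanishes if it
vanishes on every $(\sigma_1\otimes\mb H)_K[1/p]$. These spaces are sums of
classical eigenspaces. Hence $R$ acts on $\mb H$, and $R[\gal\Q]$ acts through
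its image in $\End_R(\V)$. That image is the whole matrix algebra, by Assumption
\ref{ass}(2), and (2) is Morita equivalence.

A power of $\mf m_R$ maps $M$ into $\mf m_\Lambda M$. So $\mf m_R$ acts with
spectral radius less than $1$ on each Banach completion of $D(K)\otimes M$, and
analytic functions on $\mf X$ act. On a classical eigenspace both $\Delta_\tau$
and $\gamma_\tau$ act as $(k_\tau-1)^2$. This proves (3), by the argument of \cite{dps}.
\end{proof}

\subsection*{Petersson products}
Let $X,Y$ be the standard basis of the two-dimensional representation, so that
$\mb v=\bigotimes X^{n_\tau}$ is the highest weight vector of $\sigma$. Pair
$\Sym^n$ with itself so that $\langle X^n,Y^n\rangle=1$. A class $\varphi$ in the
top step $\Fil^w$ of the $\Pi$-part of de Rham cohomology is represented, on the
identity component, by a holomorphic form
\[
(2\pi i)^w\sum_\mu a_\mu(\varphi)\,q^\mu\prod_\tau(z_\tau X+Y)^{n_\tau}dz_\tau.
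\]
For a similar class $\varphi'$ in the $\Pi^\vee$-part, let $a'_\mu(\varphi')$ be the
coefficients of its translate by $\diag(-1,1)\in\mr{GL}_2(\A_F^\infty)$. Let
$\Phi$ and $\Phi'$ be the corresponding Kirillov functions on the finite ideles,
for opposite additive characters. We scale them so that
$a_\mu(\varphi)a'_\mu(\varphi')=\mu^k\Phi(\mu)\Phi'(\mu)$. Put
$\Omega(\varphi,\varphi')=(2\pi i)^{2d}\langle F_\infty\varphi,\varphi'\rangle$, using
the de Rham Poincar\'e pairing at a neat level $\prod\bar U_v$ in
$\mr{PGL}_2(\widehat\OO_F)$.

\begin{lemma}\label{rs}
Let $S'$ be a finite set of finite places containing those dividing $l$. Suppose
that $\Phi$ and $\Phi'$ are products of local functions, and that outside $S'$
the level is maximal and these functions are the normalized spherical ones. Then
\[
\Omega(\varphi,\varphi')\sim\Gamma(k)\,L^{S'}\prod_{v\in S'}
\zeta_v(2)\,[\mr{PGL}_2(\OO_{F_v}):\bar U_v]\int_{F_v^\times}\Phi_v\Phi'_v\,\frac{da}{|a|}.
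\]
At tame level $U^p$, the factor at $v\mid l$ is a unit if $\Phi_v=\Phi'_v$ is the
characteristic function of a coset of $1+l\OO_{F_v}$.
\end{lemma}
\begin{proof}
Up to powers of $2$ and $i$, the pairing $\langle F_\infty\varphi,\varphi'\rangle$ is
$\pi^{|k|-d}$ times the Petersson integral for the hyperbolic measure. The total
volume is $\pi^{-d}\zeta_F(2)$ times the index of the level, up to powers of $2$
and of the square root of the discriminant. For the probability measure, the
Rankin--Selberg formula \cite[\S4]{lm} gives $L^{S'}/\zeta_F^{S'}(2)$ times the
local Kirillov pairings at $S'$ and at infinity. Those at infinity are
$\int_0^\infty a^{k_\tau}e^{-4\pi a}\,da/a=(4\pi)^{-k_\tau}(k_\tau-1)!$. This gives
the formula. For $v\mid l$ of residue characteristic $\ell$, the group
$\bar U_v$ is pro-$\ell$, so its index times $\zeta_v(2)$ is a power of $\ell$.
\end{proof}

\section{Whittaker spaces}\label{whittaker}

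Choose an ordered basis $g_1,\dots,g_{3d}$ of the uniform group $K$ in which
$g_1,\dots,g_d$ generate $K^+$ and the others are diagonal or lower unipotent. Put
$b_i=g_i-1$. The graded ring of $\Lambda/\vpi$ is the polynomial ring $\F[b]$. Its
$\overline\F$-points are the linear forms on $K/K_2=\mf{sl}_2(\OO_F/p)$. Using the
trace form, we view them as tuples $\xi=(\xi_\tau)$ in $\mf{sl}_2(\overline\F)$.
Let $\mc G_0$ be the graded module of $M/(\vpi,y)M$ for the $\mf m_\Lambda$-adic filtration.

\begin{prop}\label{support}
The support of $\mc G_0$ has dimension at most $d$. It contains only finitely
many points whose restriction to the upper nilpotent subalgebra is
$\Tr\colon\OO_F/p\to\F_p$. The module $M$ is flat over $B$.
\end{prop}
\begin{proof}
Filter $M/\vpi M$ by the powers of $(y)$, and filter each graded piece by the
powers of $\mf m_\Lambda$. This gives a bigraded $\F[y,b]$-module $\mc G$ with
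quotient $\mc G_0$. Choose a finite bigraded free resolution of $\mc G$, starting
with generators of bidegree $(0,0)$. By completeness and the $\OO$-flatness of
$M$, it lifts to a free resolution of $M$ over $B[[K]]$. A matrix entry of
prescribed bidegree $(i,i')$ differs from its symbol by a multiple of $\vpi$ and
by monomials of lexicographically larger bidegree.

Fix an integer $C_0$ larger than all the numbers $|i|+1$. For rational $s>0$,
define a valuation on $B[[K]][1/p]$ by
\[
\val\Bigl(\sum r_{\alpha\beta}\,y^\alpha b^\beta\Bigr)
=\min\bigl(s\ord r_{\alpha\beta}+s|\alpha|/C_0+|\beta|\bigr).
\]
For large $s$ the completion has graded ring $\F[\vpi^{\pm1},y,b]$
\cite[Theorem 4.5]{st}, and the errors above have valuation greater than
$si/C_0+i'$. Thus the symbols of the differentials are unchanged, and the base
change $M_s$ of $M$ to this completion has graded module $\mc G[\vpi^{\pm1}]$.

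Choose $s$ so that $\val(p)=p^r(p-1)$, with $r$ large. Then $p^r\log g_i$ has
valuation $p^r$ and symbol $b_i^{p^r}+p^{-1}b_i^{p^{r+1}}$. So
$p^{2r+2}\Delta_\tau$ has valuation $2p^r<\val(p)$, and up to a unit its symbol is
\begin{equation}\label{symbol}
\tr\Bigl(\bigl((\mr{Fr}^r\xi)_\tau+p^{-1}(\mr{Fr}^{r+1}\xi)_\tau\bigr)^2\Bigr),
\end{equation}
where $\mr{Fr}$ raises each coordinate $b_i$ to the $p$-th power. On the other
hand, $R$ acts on $M_s$ with norm at most $1$, and $\gamma_\tau$ acts through its
restriction to the affinoid $\ord y\geq1/C_0$, which does not depend on $r$.
For large $r$, therefore, $p^{2r+2}\gamma_\tau$ raises valuations by at least
$\val(p)$. By Proposition \ref{completed}(3), the symbol \eqref{symbol} kills
$\mc G[\vpi^{\pm1}]$, so each of its coefficients in $p^{-1}$ kills $\mc G$. As
$\mr{Fr}$ permutes the embeddings, every $\xi$ in the support of $\mc G_0$ satisfies
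\[
\tr(\xi_\tau^2)=0,\qquad\tr\bigl(\xi_\tau\,(\mr{Fr}\,\xi)_\tau\bigr)=0
\qquad\text{for all }\tau.
\]

Thus each $\xi_\tau$ is nilpotent. If two consecutive members of a Frobenius cycle
are nonzero, the kernel of one is the Frobenius of the kernel of the other. A
cycle with no zero member has finitely many choices of kernels. In any other
cycle, each run of nonzero members has one free kernel and is preceded by a zero.
Counting one scalar for each nonzero member gives dimension at most $d$. If $\xi$
restricts to $\Tr$, every $\xi_\tau$ has lower left entry $1$, and only finitely
many $\xi$ remain.

Finally, $M$ is Cohen--Macaulay of grade $2d$ over $B[[K]]$, and we have shown that
its fibre has grade at least $2d$ over $\F[[K]]$. Flatness follows from the miracle
flatness criterion \cite[Proposition A.30]{gn}.
\end{proof}

The Koszul complex of the elements $y_i\otimes1-1\otimes y_i$ on $B\hot_\OO M$
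resolves $M$ over $B[[K]]$. Dualizing it gives
\begin{equation}\label{duality}
R\Hom_{B[[K]]}(M,B[[K]])[2d]=M'.
\end{equation}
The identity of $M$ therefore defines a class
\[
\mf c\in H_{2d}(K,M'\hot_BM)=H^d(K,M'\hot_BM).
\]
The two actions of $R$ agree on $\mf c$, and its restriction to $K_j$ is the class
obtained by using $K_j$ in place of $K$. Tensoring \eqref{duality} with $\sigma$
over $K_j$ recovers Poincar\'e duality on $Y_j$, once $\Ext^{2d}_B(-,B)$ is
identified with $\Hom_\OO(-,\OO)$ by the residue in the variables $y$.

Let $m$ be large, and let $\OO_m$ be the ring of integers of $E_m=E(\zeta_{p^m})$.
The formula $\psi(g)=\zeta_{p^m}^{\Tr g_{12}}$ defines a character of $K^+K_{m-1}$.
Put $\psi_i=\psi(g_i)$ for $i\leq d$ and $\psi_i=1$ for $i>d$, and set
\[
\lambda=\zeta_{p^{m-1}}-1,\qquad z_i=(g_i-\psi_i)/\lambda,\qquad
B_m=\OO_m[[y/\vpi]],\qquad\mc D=B_m[[z_1,\dots,z_{3d}]].
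\]
Here $\OO_m[[z]]$ is noncommutative. It is the completion, at the maximal ideal
containing the $z_i$, of the unit ball $\OO_m\langle b/\lambda\rangle$ of the
distribution algebra of radius $|\lambda|$. Modulo the maximal ideal of $B_m$,
the ring $\mc D$ becomes a commutative power series ring, namely the completion
of $\F[b]$ at the point $\xi_0=\Tr g_{12}$ (with scalars extended to the residue
field of $\OO_m$, which we still call $\F$).

Let $I\subset E_m[K^+]$ be the kernel of $\psi$, and put
\[
\mc M=\mc D[1/p]\otimes_{B[[K]]}M,\qquad\Wh=\mc M/I\mc M.
\]
Define $\mc D'$, $\mc M'$ and $\Wh'$ using $M'$ and $\psi^{-1}$. The group $K^+$
acts trivially on $\Wh'\hot\Wh$. Evaluating the image of $\mf c$ on the
fundamental class of $K^+$ gives an element $\mf c_{\Wh}\in\Wh'\hot\Wh$.

\begin{prop}\label{pairing}
There is a constant $c$ such that the following holds for all large $m$. The
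modules $\Wh$ and $\Wh'$ are finite projective over $B_m[1/p]$, and the tensor
products defining them have no higher Tor. The element $\mf c_{\Wh}$ is inverse to
a perfect pairing $\langle\ ,\ \rangle\colon\Wh'\times\Wh\to B_m[1/p]$, for which
$R$ is self-adjoint. On the images of $M'$ and $M$ we have
\[
\langle M',M\rangle\subset\lambda^{-c}B_m.
\]
\end{prop}
\begin{proof}
By flatness, a finite graded free resolution of $\mc G_0$ lifts to a free
resolution $\mc F$ of $M$ over $B[[K]]$. Let $c$ bound the degrees of its basis
vectors. In $\mc D[1/p]\otimes\mc F$, multiply each basis vector of degree $i$ by
$\lambda^{-i}$, and let $\mc F^\circ$ be the $\mc D$-span. Once $c\ord\lambda<1$,
this is a subcomplex. Its reduction $\bar{\mc F}$ modulo the maximal ideal of
$B_m$ is the resolution of $\mc G_0$, completed at $\xi_0$. Put
$\mc F'^\circ=\Hom_{\mc D}(\mc F^\circ,\mc D)[2d]$, viewed over $\mc D'$ through
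$g\mapsto g^{-1}$. Let $\mc W$ and $\mc W'$ be the quotients of these two
complexes by the first $d$ variables.

The reduction $\bar{\mc W}$ is a perfect complex over
$\mc P=\F[[z_{d+1},\dots,z_{3d}]]$. Its homology has finite length by Proposition
\ref{support}, and the same then holds for its dual. By Nakayama's lemma, $\mc W$
and $\mc W'$ are perfect over $B_m$. By \eqref{duality}, after inverting $p$ they
compute the derived versions of $\Wh$ and $\Wh'$.

The trivial $\Lambda$-module has a free resolution whose differentials agree with
those of the Koszul complex on the $b_i$, modulo $(p)+(b)^2$ \cite[V.2.2]{lazard}.
Use it to form the cochain complex of $K$ acting diagonally on
$\mc F'^\circ\hot_{B_m}\mc F^\circ$, and multiply the $i$-cochains by $\lambda^i$.
The operator $b_i/\lambda$ is integral and reduces to $z'_i+z_i$. So we obtain a
complex $\mc C$ whose reduction is the Koszul complex on these elements. The map
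\[
\mc C[3d]\to\mc F'^\circ\otimes_{\mc D}\mc F^\circ=\End(\mc F^\circ)[2d],
\]
which divides top cochains by $\lambda^{3d}$, is a quasi-isomorphism because its
reduction is. Hence $\lambda^{3d}\mf c$ is represented by a cocycle of $\mc C$
lifting the identity. Restrict this cocycle to $K^+$, divide its top component by
$\lambda^d$, and project to $\mc W'\hot\mc W$. We obtain a cycle $\mf c^\circ$
representing $\lambda^{2d}\mf c_{\Wh}$.

We claim that $\mf c^\circ$ induces a quasi-isomorphism
$R\Hom_{B_m}(\mc W,B_m)\to\mc W'$. It suffices to check this on reductions. There
$\mf c^\circ$ is obtained by lifting the identity of $\bar{\mc W}$ to the Koszul
complex of $(z'_i+z_i)_{i>d}$ on $\Hom_{\mc P}(\bar{\mc W},\mc P)\hot\bar{\mc W}$,
and taking the component of Koszul degree zero. This recipe defines a morphism
of exact functors
\[
R\Hom_\F(-,\F)\to R\Hom_{\mc P}(-,\mc P)[2d]
\]
on perfect complexes with finite length homology. Such complexes are generated by
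the Koszul resolution of $\F$, which is a tensor product of one-variable
complexes $\mc Pu_1\xrightarrow{z}\mc Pu_0$. For one of these, the obvious lift
of the identity has differential $\pm(z'+z)\,u_1^*\otimes u_0$. The component in
question is thus $\pm u_1^*\otimes u_0$, which generates the homology. This proves
the claim.

After inverting $p$, the complexes $\mc W$ and $\mc W'$ are perfect, mutually
dual, and have no homology in negative degrees. So both are projective modules in
degree zero. The pairing inverse to $\mf c^\circ$ is integral on
$H_0(\mc W')\times H_0(\mc W)$, and the one inverse to $\mf c_{\Wh}$ is
$\lambda^{2d}$ times it. Finally, $\mc F$ maps into $\mc F^\circ$, and its dual
maps into $\lambda^{-c}\mc F'^\circ$.
\end{proof}

We next relate $\Wh$ to classical forms. Let $A=C[[y]]$ be the completed local
ring of $\mf X$ at $x$, with scalars extended to $C$. Let $\mc L$ be the
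$x$-component of $\varprojlim_i(\mc M/(I,y)^i\mc M)\otimes_{E_m}C$. For $j\geq m$,
the $x$-component of $(\sigma\otimes M)_{K_j}\otimes C$ is $(\Pi^\infty)^{U^pK_j}$.
Let $\Pi_\psi$ be its direct summand on which $K^+K_{m-1}$ acts by $\psi$.

\begin{lemma}\label{classical}
The module $\mc L$ is finite free over $A[[e]]=A[[(e_\tau)_\tau]]$. It carries an
action of $\mf g$ in which $\Delta_\tau$ acts as $\gamma_\tau$. The natural map
$(\Pi^\infty)^{U^pK_j}\to(\sigma\otimes\mc L)_{\mf g}$ is the projection onto $\Pi_\psi$.
\end{lemma}
\begin{proof}
The $I$-adic completion of $E_m[K^+]$ acts through $E_m[[e]]$, so freeness follows
from the Tor-independence in Proposition \ref{pairing}. The adjoint action of
$K^+$ on $\mf g$ is polynomial of degree two, so
$\mf gI^i\mc M\subset I^{i-2}\mc M$. Thus $\mf g$ acts on $\mc L$, and Proposition
\ref{completed}(3) gives the action of $\Delta_\tau$.

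Up to a scalar, the Weierstrass polynomial of $\log g_i$ in $z_i$ is
$g_i^{p^{m-2}}-\psi_i^{p^{m-2}}$. Multiplying the $\log g_i$ by
$p^{m-2}/\lambda^{p^{m-2}}$ gives a Lie lattice in $\OO_m[[z]]$ whose
Chevalley--Eilenberg complex reduces to the Koszul complex of a regular
sequence, namely unit multiples of the $z_i^{p^{m-2}}$. So the quotient of
$\OO_m[[z]][1/p]$ by $\mf g$ has dimension $p^{3d(m-2)}=[K:K_{m-1}]$. This quotient
is spanned by $K$, and $K_{m-1}$ acts on it by $\psi$. It is therefore the full
block of $E_m[K/K_m]$ on which $K_{m-1}$ acts by $\psi$.

Since $K$ acts trivially on $\sigma$ modulo $p$, the map
$g\otimes s\mapsto gs\otimes g$ extends to $\mc D\otimes\sigma\to\sigma\otimes\mc D$.
It is bijective because its reduction is. Thus $\sigma\otimes\mc M$ is the base
change of $\sigma\otimes M$, and taking $\mf g$-coinvariants amounts to taking
$(K_{m-1},\psi)$-coinvariants of $\sigma\otimes M$. Completion at $I$ then selects
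the part on which $K^+$ acts by $\psi$.
\end{proof}

We will pass from group cohomology to Lie algebra cohomology by Lazard's
isomorphism, and we need its normalization. For $j$ large compared with $m$, the
actions of $K_j$ on $\mc M$, $\mc M'$ and their completed tensor product extend to
the distribution algebra of $K_j$ of radius $|p|^{1/2}$. Over its unit ball,
Lazard's resolution and the Chevalley--Eilenberg resolution, rescaled by powers
of $p^{1/2}$, lift the same Koszul resolution. They are therefore isomorphic.
Hence the fundamental classes are given, up to units, by
\begin{equation}\label{volume}
[K_j]=p^{3jd}\textstyle\bigwedge_\tau(e_\tau\wedge h_\tau\wedge f_\tau),
\qquad[K^+]=p^d\bigwedge_\tau e_\tau.
\end{equation}
Fix such a $j$. We also write $\mf c$ for the image of $\mf c$ in
$H^d(\mf g,\mc L'\hot_A\mc L)$.

\section{The reciprocity law}\label{reciprocity}

Let $\mf d$ be the different of $F$. In the torus with characters $q^\mu$,
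$\mu\in p^{-1}\mf d^{-1}$, consider the affinoid $\mathbb D$ defined by
$|q^\mu|=|p|^{\Tr\mu}$. Over a finite extension of $\Q_p$, the Tate--Mumford
construction at the cusp $\infty$ gives a map $\mathbb D\to Y_1$ \cite[\S4]{rap}.
Over $\mathbb D_C$, the tower $(Y_j)$ reduces to the Kummer $K^+$-torsor
$\mathbb D_\infty$ obtained by extracting $p$-power roots of the $q^\mu$. This is
an affinoid perfectoid space. An element $g$ of a small open subgroup of
$\gal{\Q_p}$, acting so as to fix these roots, changes the level structure by
$\diag(\kappa(g),1)$ up to the centre.

Put $\mu_0=p^{-m}$. The group $K^+$ acts on the element $[q^\flat]^{\mu_0}$ of
$\mathbb B^+_{\dR}(\mathbb D_\infty)$ by the character
\[
\Psi(n(b))=\psi(n(b))\exp(p^{-m}\Tr(b)\,t),
\]
for a suitable choice of the system $(\zeta_{p^i})$ defining $\psi$ and $t$. By
Proposition \ref{completed}(1), the identity of $\mb H'$ is a class in
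$H^d(Y_1,\mb H')$. Let $\mb H'\to V$ be a continuous $K^+$-equivariant map to a
finite-dimensional $E_m$-vector space. Restrict the class to $\mathbb D_C$, push
it to $V\otimes\mathbb B^+_{\dR}$, and apply the map
\[
H^d(\mathbb D_C,V\otimes\mathbb B^+_{\dR})
=H^d(K^+,V\otimes\mathbb B^+_{\dR}(\mathbb D_\infty))
\to H^d(K^+,V\otimes_{E_m}B^+_{\dR}(\Psi))
\]
which extracts the coefficient of $[q^\flat]^{\mu_0}$. The equality is
\cite[Theorem 6.5]{scholze}. Evaluating on $[K^+]$ gives an element
\[
P'\in(V\otimes_{E_m}B^+_{\dR}(\Psi))_{K^+},
\]
functorial in $V$. The same construction for $\mb H$, at the translate of the cusp
by $\diag(-1,1)$, gives an element $P$, with $\Psi^{-1}$ in place of $\Psi$. We
state the next proposition for $P'$; it holds equally for $P$.

\begin{prop}\label{cusp}
\leavevmode
\begin{enumerate}
\item If $K^+$ acts on $V$ by $\psi^{-1}$, then $\lambda^dP'$ lies, modulo $t$, in the
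$\OO_C$-span of the image of $\mb H'$.
\item Let $g$ lie in a small open subgroup of $\gal{\Q_p}$. The simultaneous action
of $g$ on $\mb H'$ and $B^+_{\dR}$, and of $\diag(\kappa(g)^{1/2},\kappa(g)^{-1/2})$ on
$\mb H'$, multiplies $P'$ by a fixed power of $\kappa(g)$.
\item View $\mb v\otimes P'$ modulo $t$ as a functional on $\V_x\otimes\Pi_\psi$. It
vanishes on every Hodge--Tate component except the one coming from $\Fil^w$. For
$\varphi\in\Fil^w$, its value on $t^{-w}\varphi$ is a fixed unit times
$p^da_{\mu_0}(\varphi)$.
\end{enumerate}
\end{prop}
\begin{proof}
Modulo $t$ we can make the construction with $\widehat\OO^+$, which is almost
acyclic on $\mathbb D_\infty$. The coefficient of $q^{\mu_0}$ in a power-bounded
function has absolute value at most $|p|^{-d/p^m}<|\lambda|^{-d}$. This gives (1).
Part (2) follows from the Galois action on the level structure, since the
universal class is invariant up to a Tate twist. The centre and the orientation
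of $K^+$ contribute only powers of $\kappa$.

The functional in (3) restricts a class to $\mathbb D_C$, projects $\sigma$ to its
coinvariant line under $K^+$, extends scalars to $\widehat\OO$, and takes a
coefficient. On any finite Kummer cover of $\mathbb D$, the group
$H^d(\widehat\OO)$ is $\Omega^d\hot C(-d)$, which has a single Hodge--Tate weight.
This gives the vanishing. The comparison isomorphism is induced by the filtered
Poincar\'e lemma, so it commutes with restriction to $\mathbb D$. On the torus it
sends $d\log q^\mu=2\pi i\Tr(\mu\,dz)$ to $\pm t$ times the Kummer cocycle of
$q^\mu$, and modulo $t$ it is linear over functions. The coinvariant line is a
Tate twist, on which $2\pi i$ likewise corresponds to $\pm t$. So $t^{-w}\varphi$
maps to $\pm\sum a_\mu q^\mu$ times the class $\bigwedge dz_\tau$ of $K^+$. By
\eqref{volume}, that class takes the value $p^d$ on $[K^+]$, up to a unit.
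\end{proof}

In particular, reduction modulo $t$ gives vectors
\[
P\in\V\otimes_R(\Wh/y\Wh)\otimes C,\qquad P'\in\V^\vee\otimes_R(\Wh'/y\Wh')\otimes C.
\]
Our aim is to compute $\langle P',\mb1_xP\rangle$.

Let $\mb L_\tau$ be the $\tau$-component of Fontaine's module $D^+_{\mr{dif}}$
\cite{fontaine} for the dual of the universal deformation over $A$. It is free of
rank two over $A[[t_\tau]]$. Add a constant to its connection $\nabla$ so that the
Sen weights sum to zero. Since these weights differ by $k_\tau-1>0$ at $x$, there
is a basis with
\[
\nabla u_\tau^-=-\Bigl(\frac{k_\tau-1}2+a_\tau\Bigr)u_\tau^-,\qquad
\nabla u_\tau^+=\Bigl(\frac{k_\tau-1}2+a_\tau\Bigr)u_\tau^++c_\tau t_\tau^{k_\tau-1}u_\tau^-,
\]
where $a_\tau,c_\tau\in\mf m_A$. We scale it so that, at $x$, the map
$u_\tau^+\mapsto t_\tau^{k_\tau-1}u_\tau^-$ is the transpose of $N_\tau$.

By Kato's formula \cite[II.1.2, II.1.4]{kato}, the image of a class in
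$H^1(F_v,W\otimes B^+_{\dR})$ is the cup product of its dual exponential with
$\log\kappa$. In other words, $\exp^*$ is the derivative of $\nabla$. Hence
\begin{equation}\label{jac}
\det(\exp^*)=\pm\Jac\cdot\det(dy),\qquad\text{where}\quad
\Jac=\det\frac{\partial(a_\tau,c_\tau)}{\partial(y_1,\dots,y_{2d})}(x).
\end{equation}
By Lemma \ref{pt}, the $a_\tau$ and $c_\tau$ form a regular system of parameters of
$A$. We have $\gamma_\tau=(k_\tau-1+2a_\tau)^2$, and the formulas
\begin{equation}\label{action}
e_\tau=p^{-m}t_\tau,\qquad h_\tau=2\nabla+1,\qquad
f_\tau=(4e_\tau)^{-1}\bigl(\gamma_\tau-(h_\tau-1)^2\bigr)
\end{equation}
make $\mb L=\widehat\bigotimes_A\mb L_\tau$ a $\mf g$-module. Its $A[[e]]$-dual
$\mb L'$ is a $\mf g$-module by the same formulas, with the dual connection and
with $e_\tau=-p^{-m}t_\tau$. Put $u^\pm=\bigotimes u_\tau^\pm$, and let
$u'\in\mb L'$ be the dual basis vector to $u^+$. It has lowest weight. Modulo
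$(e,y)$, the modules $\mb L$ and $\mb L'$ become $\V_x^\vee\otimes C$ and $\V_x\otimes C$.

\begin{lemma}\label{extend}
There are $A[[e]]$-linear maps of $\mf g$-modules $P\colon\mb L\to\mc L$ and
$P'\colon\mb L'\to\mc L'$ whose reductions modulo $(e,y)$ are $\mb1_xP$ and $\mb1_xP'$.
\end{lemma}
\begin{proof}
Apply the construction of $P$ to the quotients $\V\otimes_R\mc M/(I,y)^i\mc M$.
Taking coinvariants sets every $e_\tau$ equal to $p^{-m}t$. Let a subscript
$\Delta$ denote the quotient by all the differences $e_\tau-e_{\tau'}$. Then
$\mb L_\Delta$ is $D^+_{\mr{dif}}(\V^\vee)$, with its connection shifted by a
constant. By Proposition \ref{cusp}(2), $P$ is a Galois eigenvector, so it
descends from $B^+_{\dR}$ to $D^+_{\mr{dif}}$. It thus defines an $A[[t]]$-linear
map $\mb L_\Delta\to\mc L_\Delta$ that commutes with $\sum h_\tau$ up to an additive constant.

By Proposition \ref{cusp}(3), the image of $\mb v\otimes P(u^-)$ in $\Pi_\psi$
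represents a Fourier coefficient. This functional is nonzero, as the vectors
constructed in Lemma \ref{howe} below show. So $P(u^-)$ has weight
$-\sum n_\tau$, as does $u^-$, and the constant is zero.

It remains to extend the map from the diagonal. The following analysis applies to
both $\mc L$ and $\mb L$. The Casimir relation shows that
$(h_\tau-1)^2-\gamma_\tau$ maps $\mc L$ into $e_\tau\mc L$. So $\mc L$ has an
$A[[e]]$-basis of generalized weight vectors, whose $\tau$-weights modulo $\mf m_A$
are $-n_\tau$ (``low'') or $n_\tau+2$ (``high''). Let $\mc V$ be the generalized
weight space that is high at every $\tau$, and put
$\nu_\tau=(h_\tau-n_\tau-2)/2$ on $\mc V$. The submodule
$\mc V^\tau=\mc V\cap e_\tau\mc L$ is spanned by multiples of the basis vectors that
are low at $\tau$. The Casimir relation gives $\nu_\tau=-a_\tau$ on $\mc V^\tau$
and $\nu_\tau=a_\tau$ on $\mc V/\mc V^\tau$. Thus
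\[
\nu_\tau^2=a_\tau^2,\qquad\mc V^\tau=\ker(\nu_\tau+a_\tau).
\]
Every nonzero weight space of $\mc L$ is a Laurent monomial in the $e_\tau$ times
an intersection of some of the $\mc V^\tau$. So $\mc L$ is recovered functorially
from $\mc V$ and the $\nu_\tau$.

A weight space of $\mc L_\Delta$ of large weight is a copy of $\mc V$. Hence $P$
gives a map $\mc V(\mb L)\to\mc V(\mc L)$ commuting with $\sum\nu_\tau$. The $2^d$
elements $\sum\pm a_\tau$ of the domain $A$ are distinct. So over its fraction
field, each $\nu_\tau$ is a polynomial in $\sum\nu_\tau$, the same for both modules.
Thus $P$ commutes with each $\nu_\tau$, and extends to a map $\mb L\to\mc L$ commuting
with $e_\tau$ and $h_\tau$. It commutes with $f_\tau$ by the last formula of
\eqref{action}. The argument for $P'$ is the same.
\end{proof}

Let $\mb p\in\Pi_\psi$ and $\mb p'\in\Pi'_\psi$ be the images of
$\mb v\otimes P(u^-)$ and $\mb v\otimes P'(u')$. They depend only on $P$ and $P'$
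modulo $t$. Let $\beta$ be their Poincar\'e pairing on $Y_j$. We compute $\beta$
in two ways.

\begin{lemma}\label{howe}
The functionals $a_{\mu_0}$ and $a'_{\mu_0}$ are nonzero on $\Pi_\psi$ and $\Pi'_\psi$, and
\[
p^{(3j-1)d+m(|k|-d)}\,\Gamma(k)\,\beta\sim\Omega/L^S.
\]
\end{lemma}
\begin{proof}
Let $v\mid p$ and $r=m-1$. In the Kirillov model of $\Pi_v$, the characteristic
function of $\OO_{F_v}^\times$ is fixed by all integral matrices that are upper
unipotent modulo $p^r$, since $m$ is large. So its translates by $n(b/p^r)$, for
$b\in\OO_{F_v}$, are fixed by the lower unipotent matrices of level $p^{2r}$. The
characteristic function of $1+p^r\OO_{F_v}$ is a linear combination of these.
Translating by $\diag(p^m,1)$, we find that the characteristic function of
$\mu_0(1+p^{m-1}\OO_{F_v})$ transforms under $K^+K_{m-1}$ by $\psi$.

Let $\mb h\in\Pi_\psi$ be a vector whose Kirillov function at $S$ is a multiple of
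the characteristic function of $\mu_0\prod_{v\mid pl}(1+lp^{m-1}\OO_{F_v})$, and
define $\mb h'$ likewise. Every vector of $\Pi_\psi$ has Kirillov function constant
on this coset. The invariant pairing is proportional to the integral of the
product of Kirillov functions, so $\langle\mb h',\cdot\rangle$ is proportional to
$a_{\mu_0}$. By Proposition \ref{cusp}(3), $\mb p'$ is a nonzero multiple of
$\mb h'$, and similarly $\mb p$ is a nonzero multiple of $\mb h$.

Let $\varphi$ and $\varphi'$ be the de Rham classes given by $u'\otimes\mb h$ and
$u^-\otimes\mb h'$, multiplied by the appropriate powers of $t$. Scale $\mb h$ and
$\mb h'$ so that $a_{\mu_0}(\varphi)=a'_{\mu_0}(\varphi')=1$. Then
$\langle\mb p',\mb h\rangle\sim\langle\mb h',\mb p\rangle\sim p^d$, so
$\langle\mb h',\mb h\rangle\sim p^{2d}/\beta$. Since
$t^{|k|-d}u'\otimes u^-=\pm\bigotimes N_\tau$, we obtain
\[
\Omega(\varphi,\varphi')\sim p^{2d}\,\Omega/\beta.
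\]
Now apply Lemma \ref{rs}. At $p$, the level contributes $p^{3jd}$, the coset has
volume $p^{-(m-1)d}$, and the normalization of the coefficients contributes
$\mu_0^{-|k|}$. Thus
$\Omega(\varphi,\varphi')\sim p^{3jd-(m-1)d+m|k|}\,\Gamma(k)L^S$. Comparing the two
expressions proves the lemma.
\end{proof}

\begin{prop}\label{lie}
We have
$\langle P',\mb1_xP\rangle\sim p^{(3j-1)d+m(|k|-d)}\,\Gamma(k)\,\beta\cdot\Jac$.
\end{prop}
\begin{proof}
\emph{Step 1: reduction to a scalar.} Restrict $\mf c$ to $\mf n$ and evaluate on
$[K^+]$. This gives an element of $\mc L'\otimes_{A[[e]]}\mc L$ on which each
$h_\tau$ acts by $2$. It reduces to $\mf c_{\Wh}$ modulo $(e)$, so it is perfect.
It therefore identifies $\mc L$ with the $A[[e]]$-dual of $\mc L'$, with the same
shift of weights as in the duality between $\mb L$ and $\mb L'$. The transpose of
$P'$ is thus a map $P^\dagger\colon\mc L\to\mb L$ commuting with $e_\tau$ and
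$h_\tau$, and hence with $\mf g$.

The endomorphism $P^\dagger P$ commutes with the operators $\nu_\tau$ on
$\mc V(\mb L)$. On the $\tau$-th tensor factor,
\[
\nu_\tau=\begin{pmatrix}-a_\tau&\tilde c_\tau\\0&a_\tau\end{pmatrix},
\qquad\tilde c_\tau=p^{m(k_\tau-1)}c_\tau.
\]
The $a_\tau$ and $c_\tau$ are independent modulo $\mf m_A^2$. So the reduction of
$P^\dagger P$ modulo $\mf m_A$ commutes with a Borel subalgebra in each factor, and
is a scalar $\theta$. Taking its trace gives $\langle P',\mb1_xP\rangle=2^d\theta$.

Let $\mc L^*$ and $\mb L^*$ be the continuous $A$-duals. We will construct a class in
\[
\Ext^{2d}_{\mf g}(\sigma,\mc L^*)=\Ext_A^{2d}(\sigma\otimes^{\mb L}_{\mf g}\mc L,A).
\]
By Lemma \ref{classical} and the residue map, it defines a functional $\ell$ on
$\Pi_\psi$. By the description of Poincar\'e duality following \eqref{duality}, the
vector of $\Pi'_\psi$ representing $\ell$ is obtained by taking the cup product
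with $\mf c$ and evaluating on $[K_j]$. The class is pulled back from a product over
$\tau$ of classes for $\mb L_\tau$, and only the restriction of $\mf c$ to $\mf n$
will enter. So it is enough to write the calculation for one embedding. We drop
$\tau$ from the notation.

\emph{Step 2: the functional.} Let $Z(i)$ be the Verma module of highest weight
$i$, and let $\epsilon$ be the class of the extension
\[
0\to Z(-n-2)\to Z(n)\to\sigma\to0,
\]
in which the generator of $Z(-n-2)$ maps to $f^{n+1}\mb v$. As $\mb L$ is free over
$A[[e]]$, the derived $\mf g$-coinvariants of $Z(i)\otimes\mb L$ are computed by
$h+i$ acting on $\mb L/e\mb L$. They are $(A/2a)u^+$ for $i=-n-2$ and $(A/2a)u^-$
for $i=n$. Modulo $a$, the formulas \eqref{action} give
\[
fu^+=-(n+1)\,\tilde c\,e^nu^-,\qquad f^ne^nu^-=(n!)^2u^-.
\]
So the map between these two modules is multiplication by $\pm n!(n+1)!\,\tilde c$.
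The derived coinvariants of $\sigma\otimes\mb L$ are therefore the residue field of
$A$, in degree zero, generated by $\mb v\otimes u^-$.

By Shapiro's lemma, $\Ext^1_{\mf g}(Z(-n-2),\mb L^*)$ is the first
$\mf b$-cohomology of a twist of $\mb L^*$. Let $\epsilon'$ be the class of the
cocycle $e\mapsto0$, $h\mapsto(u^+)^*$, where $(u^+)^*$ is the coefficient of $u^+$
modulo $e$. The product $\epsilon'\epsilon\in\Ext^2_A(A/\mf m_A,A)$ is, up to sign,
the Koszul class of the sequence $(2a,\ n!(n+1)!\,\tilde c)$. Its residue is the
inverse of the Jacobian of that sequence. Let $\ell$ be the functional defined by
its pullback along $P^\dagger$. Then
\begin{equation}\label{ell1}
\ell(\mb p)\sim\frac{\theta}{n!\,(n+1)!\,p^{m(k-1)}\,\Jac}.
\end{equation}

\emph{Step 3: its Poincar\'e dual.} The pullback of $(u^+)^*$ along $P^\dagger$ is
$\langle P'(u'),\cdot\rangle$, and contracting this with $\mf c_{\Wh}$ gives
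$P'(u')$. By \eqref{volume}, the product $\mf c\,\epsilon'$ is thus the class in
second $\mf b$-cohomology with value $p^{-1}P'(u')$ on $e\wedge h$, up to a unit.

Using the section $f^i\mb v\mapsto f^i\mb v$ $(0\leq i\leq n)$, represent $\epsilon$
by the cocycle that vanishes on $\mf b$ and sends $f$ to $(f^n\mb v)^*$ times the
generator. Then $\mf c\,\epsilon'\epsilon$ takes the value
$p^{-1}(f^n\mb v)^*\otimes P'(u')$ on $e\wedge h\wedge f$, up to a unit. Since
$f^n\mb v=n!\,Y^n$, we have $(f^n\mb v)^*=\mb v/n!$. By \eqref{volume}, $\ell$ is
represented by a unit times $p^{3j-1}\mb p'/n!$, and so
\begin{equation}\label{ell2}
\ell(\mb p)\sim p^{3j-1}\beta/n!.
\end{equation}
For general $d$, the factorials and the powers of $p$ in \eqref{ell1} and
\eqref{ell2} are multiplied over all $\tau$. Comparing the two formulas gives the
value of $\theta$, and hence the proposition.
\end{proof}

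The powers of $p$ and the factor $\Gamma(k)$ in Lemma \ref{howe} and Proposition
\ref{lie} are the same. We have proved:

\begin{thm}\label{recip}
For all sufficiently large $m$,
\[
\langle P',\mb1_xP\rangle\sim\frac{\Omega}{L^S}\cdot\Jac.
\]
\end{thm}

\section{Congruences}\label{congruences}

\begin{proof}[Proof of Theorem \ref{main}(1) and (2)]
Consider the functional $r\mapsto\langle P',rP\rangle$ on $R_0$. By Propositions
\ref{pairing} and \ref{cusp}(1), it takes values in $\lambda^{-c'}\OO_C$, where
$c'=c+2d$ does not depend on $m$. By Lemma \ref{ci}, there is an element
\[
\mb z_m\in\lambda^{-c'}(R_0\otimes_\OO\OO_C)\qquad\text{with}\qquad
\langle P',rP\rangle=\res(r\,\mb z_m).
\]
Taking $r=\mb1_x$ gives $\mb z_m(x)=J_x\langle P',\mb1_xP\rangle$. By Theorem
\ref{recip}, Lemma \ref{ci}, equation \eqref{jac} and Lemma \ref{pt},
\[
\ord\mb z_m(x)=\lg H^2(\gal{F,S},W)+\ord\det(\exp^*)-\ord(L^S/\Omega)=\delta(\Pi).
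\]
Hence $\delta(\Pi)\geq-c'\ord\lambda$. As $m\to\infty$ we have $\ord\lambda\to0$,
and (1) follows.

For (2), write the Galois representation of $\Pi_1$ as $\rho_{x_1}\otimes\eta$. View
$\eta$ as an idele class character. Then $\eta\circ\det$ is a continuous function on
the set of components of the Hilbert modular tower, invariant under $U^pK$.
Multiplication by it and by its inverse identifies $\mb H$ and $\mb H'$ with the
corresponding modules for $\Pi_1$. This identification respects the actions of $K$
and $R$, and Poincar\'e duality. It changes $P$ and $P'$ by units, since
$\eta\circ\det$ is constant on each cusp. So the element $\mb z_m$ is the same for
$\Pi$ and for $\Pi_1$, up to a unit of $\OO$, and $\ord\mb z_m(x_1)=\delta(\Pi_1)$.

The values of $\lambda^{c'}\mb z_m$ at $x$ and $x_1$ are congruent modulo
$\vpi\OO_C$, because $R_0$ is local. Take $m$ so large that $c'\ord\lambda<1$. If
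one of these values has valuation $c'\ord\lambda$, then so does the other.
\end{proof}

Part (3) now needs only the reverse inequality at one point. In small weight this
is essentially the theorem of \cite{dfg,dim09}. We give a proof in our
normalization and under our hypotheses.

\begin{prop}\label{base}
Suppose that $\Pi$ is unramified above $p$, that $\sum(k_\tau-1)<p-1$, and that
$2k_\tau<p$ for all $\tau$. Then $\delta(\Pi)\leq0$.
\end{prop}
\begin{proof}
Let $\mathbb T$ be the quotient of $R$ classifying deformations that are
Fontaine--Laffaille above $p$ (after a fixed crystalline twist), with the weights
of $\rho$. The local lifting rings above $p$ are formally smooth by Assumption
\ref{ass}(3). Their Fontaine--Laffaille quotients are formally smooth of
codimension $2[F_v:\Q_p]$ \cite[\S2.4.1]{cht}. So $\mathbb T=R/(y_1,\dots,y_{2d})$,
where the $dy_i$ form a basis of the dual of the module $\mc Q$ of Lemma \ref{pt}.

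By the Fontaine--Laffaille modularity lifting theorem and its proof
\cite[Theorem 5.2]{gee}, $\mathbb T$ is finite over $\OO$, and its points in
characteristic zero come from automorphic representations of weight $k$ that are
unramified above $p$. These points are \'etale by Lemma \ref{pt}. We may therefore
use $\res$ and $J_x$ as in Lemma \ref{ci}, with $R_0=\mathbb T$.

Take $(T_\tau,N_\tau)$ to be a basis of $\Fil^0$ of the Fontaine--Laffaille lattice.
Because $2k_\tau-1<p$, \cite[Theorem 4.1(iii)]{bk} applies to $W(1)$ and gives
$\tam_v=0$ for $v\mid p$. Since $H^2(F_v,W)=0$, this says that
$\ord\det(\exp^*|_{\mc Q})=-\sum_{v\mid p}\ord L_v$. With $S'$ the set of places
dividing $l$, Lemmas \ref{pt} and \ref{ci} now give
\begin{equation}\label{small}
\delta(\Pi)=\ord J_x-\ord(L^{S'}/\Omega).
\end{equation}

Work on the variety $Y_0$ of level $U^p\mr{GL}_2(\OO_{F,p})$. For each geometric point
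$x'$ of $\mathbb T[1/p]$, let $\varphi_{x'}$ be the eigenform with $a_1=1$ that is
spherical outside $S'$ and has Kirillov function $1_{1+l\OO_{F_v}}$ at each
$v\in S'$. Put $\varphi=\varphi_x$, and define $\varphi'$ similarly in $\Pi^\vee$.

At the standard cusp of each component, every Fourier coefficient of
$\varphi_{x'}$ is the value at $x'$ of an element of $\mathbb T$. Indeed, it is an
integral polynomial in the Hecke eigenvalues outside $S'$, with the usual integral
normalization above $p$. Away from $p$ these eigenvalues are traces of the
universal deformation. Above $p$ they are traces of Frobenius on its
Fontaine--Laffaille module, twisted to have lowest weight zero at each embedding.
So the form
\[
\varphi_0=\sum_{x'}\res(\mb1_{x'})\,\varphi_{x'}
\]
has coefficients in $\res(\mathbb T)\subset\OO$. By the $q$-expansion principle,
$\varphi_0$ and $\varphi'$ define integral classes in the top step of de Rham
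cohomology. Moreover $\varphi=(J_x\mb1_x)\varphi_0$.

As in Proposition \ref{completed}, $H^d(Y_0,\sigma)_{\mf m}=\V\otimes_RM_0$ for an
$\OO$-free $\mathbb T$-module $M_0$, and the dual cohomology is
$\V^\vee(-d)\otimes_R\Hom_\OO(M_0,\OO)$. Since $\sum(k_\tau-1)<p-1$, Faltings's
comparison theorem identifies integral de Rham cohomology with the
Fontaine--Laffaille module of \'etale cohomology (\cite[Theorem 5.3]{faltings}; see
\cite[\S5]{dim05}). In the same range, the Fontaine--Laffaille module of
$\V\otimes_R\mathbb T$ is, up to twist, the tensor product of the $\tau$-components
for the universal deformation. Its top step is free of rank one over $\mathbb T$.

Let $\omega$ be a generator of this step, and $\omega'$ one for the dual. At $x$,
the tensor $\omega\otimes\omega'$ is a unit multiple of $\bigotimes N_\tau$. We have
$\varphi_0=\omega\otimes\mb h_0$ and $\varphi'=\omega'\otimes\mb h'$, with
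$\mb h_0\in M_0$ and $\mb h'\in\Hom_\OO(M_0,\OO)$. Therefore
\[
\Omega(\varphi,\varphi')\sim J_x\,\langle\mb h',\mb h_0\rangle\,\Omega,
\qquad\langle\mb h',\mb h_0\rangle\in\OO.
\]
By Lemma \ref{rs}, the left side is $\sim L^{S'}$. So
$\ord(L^{S'}/\Omega)\geq\ord J_x$, and \eqref{small} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3) and Corollary \ref{cor}]
Assumption \ref{ass} is unchanged by twisting. Part (1) and Proposition \ref{base}
give $\delta(\Pi_1)=0$, and part (2) then gives $\delta(\Pi)=0$.

In the corollary, conditions (1) and (2) of Assumption \ref{ass} hold for almost
all $p$, by Dimitrov's large image theorem \cite[Proposition 0.1]{dim05} and
Steinberg's tensor product theorem. If all weights are at least $3$ and $p$ is
large, the Fontaine--Laffaille modules of $\br|_{\gal{F_v}}$ and $\br(1)|_{\gal{F_v}}$
have no weight in common at any embedding. There is then no nonzero map between
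them, which is condition (3).
\end{proof}

\section{Implications and future directions}

Under the hypothesis of Theorem \ref{main}(3), the order of $H^1_f(F,W_{E/\OO})$ is
now known exactly at every weight and level. In contrast with the bound of
\cite{kp}, no error term from singularities of local deformation rings appears.
For any other $\br$ satisfying Assumption \ref{ass}, Theorem \ref{main} reduces the
conjecture for all of its automorphic lifts to the inequality $\delta\leq0$ for a
single one. We have not proved that inequality in general. The main obstacle in
Proposition \ref{base} is the bound on $\sum(k_\tau-1)$ in the integral comparison theorem.

The hypothesis that $p$ is unramified in $F$ is used seriously in Proposition
\ref{support}. When $\OO_F/p$ has nilpotents, the two Casimir relations no longer
give a finite fibre over the Whittaker character, and a finer localization would
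be needed. By contrast, in parts (1) and (2) of Theorem \ref{main}, Assumption
\ref{ass}(3) serves only to ensure that $R$ is a flat complete intersection of the
expected dimension. Those parts hold whenever this is known.

\begin{thebibliography}{99}
\bibitem{allen} P.~Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. \textbf{165} (2016).
\bibitem{allen19} P.~Allen, \emph{On automorphic points in polarized deformation rings}, Amer. J. Math. \textbf{141} (2019).
\bibitem{bk} S.~Bloch and K.~Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.
\bibitem{bhhms} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra and B.~Schraen, \emph{Gelfand--Kirillov dimension and mod $p$ cohomology for $\mr{GL}_2$}, Invent. Math. \textbf{234} (2023).
\bibitem{bl} J.-L.~Brylinski and J.-P.~Labesse, \emph{Cohomologie d'intersection et fonctions $L$ de certaines vari\'et\'es de Shimura}, Ann. Sci. \'ENS \textbf{17} (1984).
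\bibitem{ct} A.~Caraiani and M.~Tamiozzo, \emph{On the \'etale cohomology of Hilbert modular varieties with torsion coefficients}, Compos. Math. \textbf{159} (2023).
\bibitem{cht} L.~Clozel, M.~Harris and R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES \textbf{108} (2008).
\bibitem{colmez} P.~Colmez, \emph{Repr\'esentations de $\mr{GL}_2(\Q_p)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque \textbf{330} (2010).
\bibitem{cw} P.~Colmez and S.~Wang, \emph{Une factorisation de la cohomologie compl\'et\'ee et du syst\`eme de Beilinson--Kato}, arXiv:2104.09200.
\bibitem{dfg} F.~Diamond, M.~Flach and L.~Guo, \emph{The Tamagawa number conjecture of adjoint motives of modular forms}, Ann. Sci. \'ENS \textbf{37} (2004).
\bibitem{dllz} H.~Diao, K.-W.~Lan, R.~Liu and X.~Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. \textbf{36} (2023).
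\bibitem{dim05} M.~Dimitrov, \emph{Galois representations modulo $p$ and cohomology of Hilbert modular varieties}, Ann. Sci. \'ENS \textbf{38} (2005).
\bibitem{dim09} M.~Dimitrov, \emph{On Ihara's lemma for Hilbert modular varieties}, Compos. Math. \textbf{145} (2009).
\bibitem{dos} G.~Dospinescu, \emph{Actions infinit\'esimales dans la correspondance de Langlands locale $p$-adique}, Math. Ann. \textbf{354} (2012).
\bibitem{dps} G.~Dospinescu, V.~Pa\v sk\=unas and B.~Schraen, \emph{Infinitesimal characters in arithmetic families}, Selecta Math. (2025).
\bibitem{epw} M.~Emerton, R.~Pollack and T.~Weston, \emph{Variation of Iwasawa invariants in Hida families}, Invent. Math. \textbf{163} (2006).
\bibitem{faltings} G.~Faltings, \emph{Crystalline cohomology and $p$-adic Galois representations}, Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ. Press, 1989.
\bibitem{flach} M.~Flach, \emph{A generalisation of the Cassels--Tate pairing}, J. Reine Angew. Math. \textbf{412} (1990).
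\bibitem{fontaine} J.-M.~Fontaine, \emph{Arithm\'etique des repr\'esentations galoisiennes $p$-adiques}, Ast\'erisque \textbf{295} (2004).
\bibitem{gee} T.~Gee, \emph{Modularity lifting theorems}, Essential Number Theory \textbf{1} (2022).
\bibitem{gn} T.~Gee and J.~Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu \textbf{21} (2022).
\bibitem{ikm} S.~Iyengar, C.~Khare and J.~Manning, \emph{The commutative algebra of congruence ideals and applications to number theory}, arXiv:2510.05418.
\bibitem{ikmu} S.~Iyengar, C.~Khare, J.~Manning and E.~Urban, \emph{Congruence modules in higher codimension and zeta lines in Galois cohomology}, Proc. Natl. Acad. Sci. \textbf{121} (2024).
\bibitem{jiang} Y.~Jiang, \emph{Classicality for Hilbert modular forms}, arXiv:2605.18426.
\bibitem{kato} K.~Kato, \emph{Lectures on the approach to Iwasawa theory for Hasse--Weil $L$-functions via $B_{\dR}$, I}, Lecture Notes in Math. \textbf{1553}, 1993.
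\bibitem{kp} C.~Khare and S.~Patrikis, \emph{Effective bounds for adjoint Bloch--Kato Selmer groups of Hilbert modular forms}, arXiv:2611.33361.
\bibitem{kisin} M.~Kisin, \emph{Geometric deformations of modular Galois representations}, Invent. Math. \textbf{157} (2004).
\bibitem{llz} K.-W.~Lan, R.~Liu and X.~Zhu, \emph{De Rham comparison and Poincar\'e duality for rigid varieties}, Peking Math. J. \textbf{6} (2023).
\bibitem{lm} E.~Lapid and Z.~Mao, \emph{A conjecture on Whittaker--Fourier coefficients of cusp forms}, J. Number Theory \textbf{146} (2015).
\bibitem{lazard} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES \textbf{26} (1965).
\bibitem{mr} B.~Mazur and L.~Roberts, \emph{Local Euler characteristics}, Invent. Math. \textbf{9} (1970).
\bibitem{nt} J.~Newton and J.~Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. \textbf{25} (2023).
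\bibitem{pan} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves II}, arXiv:2209.06366.
\bibitem{rap} M.~Rapoport, \emph{Compactifications de l'espace de modules de Hilbert--Blumenthal}, Compos. Math. \textbf{36} (1978).
\bibitem{st} P.~Schneider and J.~Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. \textbf{153} (2003).
\bibitem{scholze} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013).
\bibitem{sor} R.~Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\mr{GL}_2$ and quaternion units}, arXiv:2602.08856; see also \emph{Gelfand--Kirillov dimensions and the $p$-adic Langlands program}, Ph.D. thesis, 2026.
\bibitem{wiles} A.~Wiles, \emph{Modular elliptic curves and Fermat's Last Theorem}, Ann. of Math. \textbf{141} (1995).
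\end{thebibliography}

\end{document}
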